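# Compact Routing with Stretch 2k

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every weighted undirected graph on $n$ vertices has a deterministic labeled routing scheme with stretch $2k$, tables of size $\tilde O(n^{1/k})$ at every vertex, polylogarithmic labels and headers, and no handshake. The best previous stretch was about $3.42k$, or $3.05k$ in unweighted graphs. Under the Erdős girth conjecture, any stretch below $2k+1$ requires tables of size $\Omega(n^{1/k})$, so our table size is optimal up to polylogarithmic factors. If the source tosses one biased coin, the expected stretch drops to $2k-1+\varepsilon$.

## 1. Introduction

Let $G=(V,E)$ be a connected undirected graph with $n$ vertices, positive edge weights and distance function $d$. A *labeled routing scheme* gives each vertex a label and a table. The source of a packet knows only its own table and the label of the target. Each vertex that receives the packet uses its table and the packet's header to choose an outgoing port, and it may rewrite the header. Port numbers are fixed by an adversary. The *stretch* is the largest ratio between the length of the walk from $s$ to $t$ and $d(s,t)$.

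Thorup and Zwick [9] obtained stretch $2k-1$ with tables of size $\tilde O(n^{1/k})$, provided that source and target first exchange information in a *handshake*. Without the handshake their stretch is $4k-5$. Whether this factor of two is necessary has been open since 2001; see [3, 4, 6, 8]. The known bounds for tables of size $\tilde O(n^{1/k})$ are as follows.

| Stretch | Routing | Table bound | Graphs | Source |
|---|---|---|---|---|
| $4k-5$ | deterministic | every vertex | weighted | Thorup, Zwick [9] |
| $4k-7+\varepsilon$ | deterministic | every vertex† | weighted | Roditty, Tov [8] |
| $\approx3.68k$ | deterministic | every vertex | unweighted | Chechik [3] |
| $\approx2.64k$ | deterministic | average | weighted | Kadria, Roditty [6] |
| $\approx3.42k$ | deterministic | every vertex† | weighted | Chechik, Kadria, Lifshitz, Roditty [4] |
| $\approx3.05k$ | deterministic | every vertex | unweighted | [4] |
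| $\approx2.47k$ | deterministic | average | weighted | [4] |
| $\approx3.07k$ expected | randomized | every vertex† | weighted | [4] |
| $\frac83k+6$ expected, additive $\frac49k$ | randomized | every vertex | unweighted | [4] |
| $2k-1$ expected | randomized | average | weighted | [4] |
| $\mathbf{2k}$ | deterministic | every vertex | weighted | **this paper** |
| $\mathbf{2k-1+\varepsilon}$ expected | randomized | every vertex | weighted | **this paper** |

† With an extra factor $\log\Lambda$, where $\Lambda$ is the ratio of the largest to the smallest distance.

### Results

A *word* has $O(\log n+\log\log(4\Lambda))$ bits. Our bounds have no other dependence on the weights.

**Theorem 1.** Let $3\le k\le\log_2n$ be an integer and let $n^{-2}\le\varepsilon\le1$. In expected polynomial time one can construct routing schemes for $G$ with

- tables of $O(k^3\varepsilon^{-1}n^{1/k}\log^2n)$ words at every vertex,
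- labels of $O(k\log n)$ words, and
- headers of $O(k^2\varepsilon^{-1}\log n)$ words,

that have the following guarantees.

**(a)** Routing is deterministic and the stretch is at most $2k-\frac1{3k}+\varepsilon$. In particular, $\varepsilon=\frac1{3k}$ gives stretch at most $2k$.

**(b)** The source tosses at most one biased coin, the packet is always delivered, and every pair has expected stretch at most $2k-1+\varepsilon$.

**(c)** For $k=4$, routing is deterministic and the stretch is at most $7+\varepsilon$.

The girth conjecture for $k$ asserts that there are graphs with $\Omega(n^{1+1/k})$ edges and girth at least $2k+2$. It is known for $k=1,2,3,5$. Assuming it, Zinovyev [11] proved that in our model, with polylogarithmic labels, stretch below $2k+1$ forces some table to have $\Omega(n^{1/k})$ bits. The bound extends to expected stretch [4, Section 2]. Applying it for $k$ and for $k-1$ gives the following.

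**Corollary.** Assume the girth conjecture and fix $k\ge3$.

- For every stretch in $[2k,2k+1)$, the optimal worst-case table size is $\tilde\Theta(n^{1/k})$ words.
- With tables of $\tilde O(n^{1/k})$ words, the optimal deterministic stretch lies in $[2k-1,2k)$, and the infimum of the achievable expected stretches is exactly $2k-1$.

Some new cases are unconditional. The optimal table size for stretch $10$ is $\tilde\Theta(n^{1/5})$, and Theorem 1(c) is optimal up to $\varepsilon$. We do not determine the optimal deterministic stretch within $[2k-1,2k)$ for $k\ge5$.

### The idea

We start from the routing scheme of Kaplan, Mulzer, Roditty and Seiferth [7] for unit disk graphs. There, a cluster of sites needs more records about faraway clusters than one site can hold, so the records are spread over the cluster. The packet first makes a local detour to the site holding the right record, which supplies intermediate targets. The detour is affordable because the cluster is small compared with $d(s,t)$. Their clusters come from a well-separated pair decomposition, and general graphs have no small one. We need a substitute.

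Put $q\approx n^{1/k}$ and $\Delta=d(s,t)$. Take a Thorup–Zwick hierarchy $A_0\supseteq A_1\supseteq\cdots$ with only about $k/2$ levels, and let $h_j(v)=d(v,A_j)$ be the *height* of $v$. In the usual analysis each unusable level gives $h_{j+1}(t)\le h_j(t)+2\Delta$. The stretch is then about $2k$, but a vertex needs about $q^2$ records. So let each vertex keep only a $1/q$ share of its records, and let $s$ consult a nearby vertex $y$ that holds the right share.

If $y$ is within distance $\Delta$ of $s$ and lacks the record, we learn that $h_{j+1}(y)\le h_j(t)+2\Delta$. Passing from $h_{j+1}(y)$ to $h_{j+1}(t)$ loses another $2\Delta$, which cancels the entire gain.

We avoid this loss by choosing $y$ **with the same height as the target**. Consider the $\tilde O(q)$ vertices of that height nearest to $s$. If $t$ is one of them, $s$ can store a shortest route to it. Otherwise all of them are within distance $\Delta$ of $s$, and every share occurs among them. These sets replace the clusters of [7].

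Two tasks remain. The packet must follow a path whose vertices do not hold the record (Section 3). The source must also decide which levels to consult without knowing $\Delta$ (Section 5).

**Other credits.** Vicinities go back to [2], the hierarchy to [10], and the coloring of vicinities to [1]. Roditty and Tov [8] used a coloring to spread a single top level of the hierarchy. Section 3 adapts their waypoint technique so that it works at every level and for arbitrary weights. Failed visits serve as lower bounds on $\Delta$ in [3, 4, 6], and randomizing the choice of a visit is due to [4]. In those papers a visit can cost $\Theta(k\Delta)$. Ours costs $O(\Delta)$.

## 2. Hierarchy, vicinities and colors

Write $k=2m+1+\kappa$ with $\kappa\in\{0,1\}$, so that $m\ge1$. Set
$$q=\lceil n^{1/k}\rceil,\qquad \ell=\lceil12q\ln n\rceil,\qquad \eta=\varepsilon/(8k^2).$$
Vertices have identifiers in $[n]=\{1,\dots,n\}$. Scale the weights so that the smallest is $1$. For a distance $x>0$, let $\overline x$ be the least integer power of $1+\eta$ that is at least $x$, and let $\overline0=0$. A rounded distance fits in $O(1)$ words.

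The construction uses one result as a black box.

**Tree routing [5, 9].** The vertices of any tree in $G$ can be given *tree labels* of $O(\log^2n)$ bits, in polynomial time, so that the tree labels of $u$ and $v\ne u$ determine the port at $u$ of the first edge on the tree path to $v$.

### The hierarchy

Given $V=A_0\supseteq\dots\supseteq A_m\ne\emptyset$, put $h_j(v)=d(v,A_j)$ for $j\le m$, and $h_{m+1}(v)=\infty$. For $j\le m$ we have $|h_j(u)-h_j(v)|\le d(u,v)$. The *bunches* of $v$ are
$$B_j(v)=\{w\in A_j: d(v,w)<h_{j+1}(v)\},\qquad 0\le j\le m.$$
In particular, $B_m(v)=A_m$.

**Lemma 2.** The sets can be chosen so that $|A_m|=O(q^{1+\kappa})$ and every bunch has $O(q^2\log n)$ vertices.

*Proof.* Keep each vertex of $A_j$ in $A_{j+1}$ independently with probability $n^{-2/k}$. For $j<m$, order $A_j$ by distance from $v$. All of $B_j(v)$ precedes the first kept vertex, so $|B_j(v)|>4n^{2/k}\ln n$ with probability at most $n^{-4}$.

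The size of $A_m$ is binomial with mean $\mu=n^{(1+\kappa)/k}\ge2$. It is zero with probability at most $e^{-2}$ and exceeds $4\mu$ with probability at most $1/4$. Hence all requirements hold together with probability at least $1/2$. ∎

For each $j\le m$, fix a shortest-path forest $F_j$ that spans $V$ and has root set $A_j$. The *pivot* $p_j(v)$ is the root of the tree containing $v$. The tree path from $p_j(v)$ to $v$ has length $h_j(v)$. Also fix a minimum spanning tree $M$ of $G$.

### Vicinities

For $U\subseteq V$ and $\rho\in[0,\infty]$, order $\{u\in U:d(v,u)<\rho\}$ by distance from $v$, breaking ties by identifier. Let $N(v;U,\rho)$ consist of the first $\ell$ vertices, or of all of them if there are fewer. This set is *full* if it has $\ell$ members. Its *radius* is the largest distance from $v$ to a member.

The *vicinities* of $v$ are
$$N(v)=N(v;V,\infty)\qquad\text{and}\qquad N_{j,z}(v)=N\bigl(v;\{u:\overline{h_j(u)}=z\},\,z/2\bigr),$$
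where $1\le j\le m$ and $z$ ranges over the rounded heights.

**Lemma 3.** Every vertex has $O(k/\eta)$ nonempty vicinities. With $O(k\eta^{-1}q\log^2n)$ words per vertex and headers of $O(\log n)$ words, any vertex can send a packet to any member of one of its vicinities and have it return. Both trips follow shortest paths.

*Proof.* Suppose $u\in N_{j,z}(v)$. Then $z/(1+\eta)\le h_j(u)\le z$ and $d(u,v)<z/2$, so $z/4<h_j(v)<3z/2$. For given $v$ and $j$, this leaves $O(1/\eta)$ values of $z$.

Now fix $(U,\rho)$. Let $y\in N(v;U,\rho)$, and let $v'$ lie on a shortest path from $v$ to $y$. Then $d(v',y)<\rho$. If $u$ precedes $y$ in the order at $v'$, then
$$d(v,u)\le d(v,v')+d(v',u)\le d(v,y),$$
and equality throughout requires $d(v',u)=d(v',y)$. So $u$ also precedes $y$ at $v$. It follows that $y\in N(v';U,\rho)$.

Thus $\{v:y\in N(v;U,\rho)\}$ spans a subtree of a shortest-path tree rooted at $y$. Each vertex of this subtree stores its own tree label and that of $y$, indexed by $y$ and the name of the vicinity. This takes $O(\log n)$ words per vicinity member, and a vertex has $O(k\ell/\eta)$ such members. The sender writes the index and both of its stored tree labels in the header, which supports both trips. ∎

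### Colors

**Lemma 4.** There is a coloring $\chi:V\to[q]$ in which every full vicinity contains all colors, and every bunch contains $O(q\log n)$ vertices of each color.

*Proof.* With the hierarchy fixed, color the vertices independently and uniformly. There are at most $n^3$ nonempty vicinities, and a full one misses a given color with probability $(1-1/q)^\ell\le n^{-12}$. By Lemma 2, a bunch contains $O(q\log n)$ vertices of a given color in expectation. A Chernoff bound and a union bound finish the proof. ∎

## 3. Itineraries

For $0\le j\le m$ and $w\in A_j$, say that $y$ **sees $w$ at level $j$** if
$$(1+\eta)\,d(y,w)<h_{j+1}(y).\tag{1}$$
This implies $w\in B_j(y)$. At level $m$, every vertex sees every $w\in A_m$.

The next lemma routes to $w$ although only vertices of color $\chi(w)$ keep a record for it. When the packet's directions run out, it makes a short detour to fetch new ones. The factor $1+\eta$ in (1) guarantees that new directions are there.

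**Lemma 5.** Suppose each vertex stores the data of Lemma 3 and its tree label in $M$. Whenever $y$ sees $w$ at level $j$, one can define an *itinerary* $I_j(y,w)$ of $O(\eta^{-1}\log n)$ words with the following property. If every vertex $y'$ of color $\chi(w)$ that sees $w$ at level $j$ stores $I_j(y',w)$, then a packet starting at $y$ with $I_j(y,w)$ in its header reaches $w$ along a walk of length at most $(1+2\eta)d(y,w)$.

*Proof.* If $y=w$, the itinerary is empty. Otherwise let $D=d(y,w)$, let $P$ be a shortest path from $y$ to $w$, and put $\tau=\eta D/n^2$.

*The initial leg.* Since $P$ has fewer than $n$ edges, one of them has weight greater than $\tau$. Let $(u,v_0)$ be the first such edge. The vertices $y$ and $u$ are joined by edges of weight at most $\tau$. By the minimax property of minimum spanning trees, the path between them in $M$ also uses only such edges, so its length is at most $\eta D/n$. The itinerary first takes the packet to $u$ in $M$ and then across $(u,v_0)$. This needs one tree label and one port.

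*The waypoints.* Suppose the itinerary has reached $v_i\in P$, and put $\pi_i=d(y,v_i)$. If $w\in N(v_i)$, it goes to $w$ by Lemma 3 and ends.

Otherwise $N(v_i)$ is full. Let $v_{i+1}$ be the first vertex after $v_i$ on $P$ that lies outside $N(v_i)$. The radius of $N(v_i)$ is at most $d(v_i,v_{i+1})$. There are two cases.

- If $d(v_i,v_{i+1})\le\eta\pi_i/3$, the itinerary goes to a vertex $y'\in N(v_i)$ of color $\chi(w)$ and ends.
- Otherwise it goes to the predecessor of $v_{i+1}$ on $P$, which lies in $N(v_i)$. It then crosses the edge to $v_{i+1}$ and continues.

Each step needs $O(1)$ words. We have $\tau<\pi_0$ and $\pi_i\le D$, and each continuation gives $\pi_{i+1}>(1+\eta/3)\pi_i$. So there are $O(\eta^{-1}\log(n^2/\eta))=O(\eta^{-1}\log n)$ steps.

*Fetching the next itinerary.* Suppose the itinerary ends with a detour from $v_i$ to $y'$. Write $\pi=\pi_i>0$, $\rho=d(v_i,y')\le\eta\pi/3$ and $D'=d(y',w)$. Then
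$$D'\le D-\pi+\rho\le D-(1-\eta/3)\pi<D.\tag{2}$$
We claim that $y'$ sees $w$ at level $j$. This is trivial for $j=m$. For $j<m$, (1) and (2) give
$$h_{j+1}(y')\ge h_{j+1}(y)-\pi-\rho>(1+\eta)D-\pi-\rho\ge(1+\eta)D'+\eta\pi-(2+\eta)\rho\ge(1+\eta)D'.$$
Hence $y'$ stores $I_j(y',w)$, which replaces the old itinerary in the header.

*The length.* By (2), the starting points of successive itineraries get strictly closer to $w$. So the packet reaches $w$ after at most $n$ itineraries, and their legs in $M$ have total length at most $\eta\,d(y,w)$.

Apart from its leg in $M$, an itinerary ending with a detour has length at most
$$\pi+\rho\le\frac{1+\eta/3}{1-\eta/3}(D-D')\le(1+\eta)(D-D').$$
For an itinerary that goes straight to $w$, the corresponding length is at most $D$. These bounds telescope to at most $(1+\eta)d(y,w)$. ∎

## 4. The scheme

### Labels and tables

The **label** of $t$ contains its identifier and, for each $0\le j\le m$:

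- the rounded height $b_j=\overline{h_j(t)}$;
- the identifier and color of $p_j(t)$;
- the tree label of $t$ in $F_j$.

The **table** of $v$ contains:

1. the data of Lemma 3, and for each nonempty vicinity of $v$, its rounded radius and the colors of its members;
2. the tree labels of $v$ in $M,F_0,\dots,F_m$;
3. the itinerary $I_j(v,w)$, for every $j$ and every $w$ of color $\chi(v)$ that $v$ sees at level $j$;
4. if $\kappa=0$, the first port of a shortest path to each vertex of $A_m$.

By Lemma 4, item 3 comprises $O(kq\log n)$ itineraries. By Lemma 2, item 4 has $O(q)$ entries. So every table has $O(k\eta^{-1}q\log^2n)$ words.

A header holds the target's label, at most one itinerary, and $O(\log n)$ further words. All sizes are therefore as stated in Theorem 1.

### What the source computes

Fix a source $s$ and a target $t$, and let $\Delta=d(s,t)$. From the label of $t$, the source identifies the vicinities
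$$N_j=N_{j+1,\,b_{j+1}}(s)\quad(0\le j<m),\qquad N_m=N(s).$$
If one of them contains $t$, the packet follows a shortest path by Lemma 3. Assume from now on that none does. In particular, $N_m$ is full.

Let $\lambda_j$ be the rounded radius of $N_j$ if $N_j$ is full, and let $\lambda_j=b_{j+1}/2$ otherwise. The target belongs to the set $U$ that defines $N_j$, but not to $N_j$ itself. So if $N_j$ is full, its radius is at most $\Delta$. If it is not full, then $\Delta\ge b_{j+1}/2$. Setting $\lambda=\max_j\lambda_j$ and $\delta=\max\{\lambda,\Delta\}$, we obtain
$$0<\lambda\le\delta\le(1+\eta)\Delta.\tag{3}$$
The source knows $\lambda$ but not $\delta$. It also computes
$$a_j=\max\{0,\ (1+\eta)^{-2}b_{j+1}-b_j\}\quad(0\le j<m),\qquad \beta_j=\sum_{i<j}a_i\quad(0\le j\le m).$$
Since $b_0=0$ and $b_{j+1}\le(1+\eta)^2(b_j+a_j)$, induction gives
$$b_j\le(1+\eta)^{2j}\beta_j.\tag{4}$$

### Probing and finishing

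If $N_j$ is full, the source can **probe level $j$**. The packet goes to the member $y\in N_j$ of color $\chi(p_j(t))$ that has the smallest identifier.

- If $y$ sees $p_j(t)$ at level $j$, then it stores an itinerary, and the probe *succeeds*. The packet goes to $p_j(t)$ by Lemma 5, and then to $t$ in $F_j$.
- Otherwise the probe *fails*, and the packet returns to $s$.

The source can also **finish** at any time. If $\kappa=1$, it does so by probing level $m$, which always succeeds. If $\kappa=0$, the packet goes to $p_m(t)$ using item 4 of the tables, and then to $t$ in $F_m$.

**Lemma 6.** Let $j<m$.

1. If $a_j>2\lambda$, then $N_j$ is full.
2. If some $y\in N_j$ does not see $p_j(t)$ at level $j$, and $N_j$ is full, then $a_j\le\lambda+\delta$.

*Proof.* If $N_j$ is not full, then $a_j\le b_{j+1}=2\lambda_j\le2\lambda$. This proves the first part.

For the second part, $y$ and $t$ have the same rounded height at level $j+1$, and $d(s,y)\le\lambda$. Therefore
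$$b_{j+1}\le(1+\eta)h_{j+1}(y)\le(1+\eta)^2d(y,p_j(t))\le(1+\eta)^2(\lambda+\Delta+b_j).$$
Rearranging gives $a_j\le\lambda+\Delta\le\lambda+\delta$. ∎

Suppose a route makes $r$ probes in total, including a successful one if there is one, and reaches $t$ through $p_j(t)$. Define its **charge** to be $X=r\lambda+\beta_j$.

**Lemma 7.** A route of charge $X$ has length at most $(1+\eta)^{2m+2}(\Delta+2X)$.

*Proof.* A failed probe has length at most $2\lambda$. A successful probe, including delivery, has length at most
$$\lambda+(1+2\eta)(\lambda+\Delta+b_j)+b_j.$$
Finishing without a probe has length at most $\Delta+2b_m$. In all cases the total is at most $(1+2\eta)(\Delta+2r\lambda+2b_j)$. Now apply (4) and $1+2\eta\le(1+\eta)^2$. ∎

## 5. Choosing the probes

Probing the levels one after another could add $\Theta(k)$ to the stretch. We show that not knowing $\delta$ costs less than $1$ in stretch, and nothing in expectation.

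Put $K=k-1=2m+\kappa$, and let $\sigma$ be the positive root of
$$2\sigma+\sigma^2/m=1.$$
Since $2\sigma+\sigma^2\ge1$, we have $\sigma\ge\sqrt2-1$ and so $\sigma^2>1/6$. As $2m\le k$, this gives
$$2\sigma\le1-\frac1{3k}.\tag{5}$$

**Lemma 8.** The source has a deterministic strategy with $X\le(K+\sigma)\delta$. It also has a strategy that tosses at most one coin and satisfies $\mathbb E X\le K\delta$.

*Proof.* Rescale so that $\lambda=1$. For $j<m$, put $g_j=a_j-1$. By Lemma 6, level $j$ can be probed whenever $g_j>1$, and a failure certifies that $\delta\ge g_j$.

Let $g^*=\max_{j<m}g_j$ and $F=\kappa+\beta_m$. After $r$ failures, a successful probe at level $j$ gives charge $r+1+\beta_j$, and finishing gives charge $r+F$. Note that
$$F\le\kappa+m(1+g^*)=K+m(g^*-1).$$

The strategy maintains the number $r$ of failures and a lower bound $L$ on $\delta$, subject to the invariant
$$1+r/m\le L\le\delta.\tag{6}$$
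Initially $(r,L)=(0,1)$. In each state the source computes
$$x=r+F-KL,$$
so that finishing now would give charge $KL+x$. From $K\ge2m$ and $r\le m(L-1)$ we get
$$m(g^*-1)\ge F-K=x+K(L-1)-r\ge x+m(L-1).$$
Equivalently,
$$g^*\ge L+x/m.\tag{7}$$

**Case 1: $x\le0$.** Finish. The charge is at most $KL\le K\delta$.

**Case 2: $x\ge1$.** Let $J$ be the largest index in $\{0,\dots,m-1\}$ with $r+1+\beta_J\le KL$. It exists because $\beta_0=0$ and $r+1\le mL\le KL$. Choose $j\le J$ maximizing $g_j$, and put $L'=g_j$.

We claim that $L'\ge L+1/m$. If $J=m-1$, this follows from (7). Otherwise $m\ge2$, and the maximality of $J$ gives
$$2mL\le KL<r+1+\beta_{J+1}\le m(L-1)+1+(m-1)(1+L')=mL+(m-1)L'.$$
Hence $L'>mL/(m-1)\ge L+1/m$, as claimed.

In particular $g_j>1$, so the source can probe level $j$, and it does so. If the probe succeeds, the charge is
$$r+1+\beta_j\le r+1+\beta_J\le KL\le K\delta.$$
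If it fails, the strategy moves to the state $(r+1,L')$, which satisfies (6). The header records this state by storing $r+1$ and $j$. Since $L$ strictly increases through the values $g_j$, Case 2 occurs at most $m$ times.

**Case 3: $0<x<1$.** Let $j^*$ attain $g^*$. By (7), $g^*>1$. So level $j^*$ can be probed, and $\beta_{j^*}\le\beta_m-a_{j^*}\le\beta_m-2$. There are two options, and each ends the route.

- **(A)** Finish now. The charge is $KL+x$.
- **(B)** Probe level $j^*$, and finish if the probe fails. On success the charge is at most $KL+x-1$. On failure it is $KL+x+1$, and (7) gives $\delta\ge L+x/m$.

The deterministic strategy takes (A) if $x\le\sigma$. The charge is then at most $KL+\sigma\le(K+\sigma)\delta$. If $x>\sigma$, it takes (B). On success the charge is less than $KL$. On failure,
$$(K+\sigma)\delta\ge(K+\sigma)\Bigl(L+\frac xm\Bigr)\ge KL+2x+\sigma+\frac{\sigma x}m\ge KL+x+2\sigma+\frac{\sigma^2}m=KL+x+1.$$

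The randomized strategy takes (B) with probability $x$, and (A) otherwise. Whether the probe would succeed is determined by $s$, $t$ and the tables, independently of the coin. If it would succeed, the expected charge is at most
$$(1-x)(KL+x)+x(KL+x-1)=KL\le K\delta.$$
If it would fail, the expected charge is
$$KL+2x\le K(L+x/m)\le K\delta.\qquad∎$$

## 6. Proof of Theorem 1

The sizes were verified in Section 4. The conclusions of Lemmas 2 and 4 can be checked in polynomial time, so we resample until they hold. The rest of the preprocessing takes polynomial time.

**Parts (a) and (b).** By Lemmas 7 and 8 and inequality (3), the deterministic stretch is at most
$$(1+\eta)^{2m+3}(2k-1+2\sigma).$$
The expected stretch of the randomized strategy is at most $(1+\eta)^{2m+3}(2k-1)$. Since $2m+3\le2k$,
$$(1+\eta)^{2m+3}\le e^{\varepsilon/(4k)}\le1+\frac{\varepsilon}{2k}.$$
This factor adds at most $\varepsilon$ to either bound. Together with (5), this proves (a) and (b).

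**Part (c).** Here $m=\kappa=1$ and $p_0(t)=t$. We arrange for a single probe to serve both levels.

Give each vertex $w$ the *key* $(\chi(p_1(w)),\mathrm{id}(w))\in[q]\times[n]$. The key can be read from the label of $w$. For each vertex $y$, greedily partition $[q]\times[n]$ into *blocks* of the form $\{c\}\times(\text{interval})$, each containing the keys of at most $\lceil|B_0(y)|/q\rceil=O(q\log n)$ vertices of $B_0(y)$. At most $2q$ blocks are needed.

During preprocessing, each $y$ independently selects one of its blocks uniformly at random. A given key is missed by the selected blocks of all members of a given full vicinity with probability at most $(1-\frac1{2q})^\ell\le n^{-6}$. By a union bound, we can resample until every full vicinity covers the key of every vertex.

If $y$ selected a block with first coordinate $c$, it additionally stores:

- $I_0(y,w)$ for every $w$ that it sees at level $0$ and whose key lies in the block;
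- $I_1(y,w)$ for every $w\in A_1$ of color $c$.

By Lemma 4, these are $O(q\log n)$ itineraries in total. Lemma 5 applies to them, since it does not restrict the color of the starting vertex. Every vertex also records the selected blocks of its vicinity members. The size bounds are unchanged.

If $a_0\le2\lambda$, the source finishes, with charge $\lambda+a_0\le3\delta$. Otherwise $N_0$ is full, and the packet goes to a vertex $y\in N_0$ whose selected block contains the key of $t$.

- If $y$ sees $t$ at level $0$, the packet uses $I_0(y,t)$. The charge is $\lambda$.
- Otherwise $a_0\le\lambda+\delta$ by Lemma 6. The packet continues from $y$ with $I_1(y,p_1(t))$ and then goes to $t$ in $F_1$. The charge is $\lambda+a_0\le3\delta$.

The proof of Lemma 7 applies verbatim to these routes. So the stretch is at most $7(1+\eta)^5\le7+\varepsilon$. ∎
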